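\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\ok}{\rule{4pt}{6pt}}
\newcommand{\step}{\smallskip\noindent$\blacktriangleright$ }
\newcommand{\mrt}{$\mathfrak{M}$rp}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\numberwithin{equation}{section}

\title{Martingale representation after last passage times\\ of uniformly elliptic diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
Let $\mathbb{F}$ be the filtration of a uniformly elliptic diffusion in divergence form on $\R^d$, $d\geq 3$, and let $\mathbb{G}$ be its progressive enlargement with a last passage time. For Brownian motion, two additional martingales restore the martingale representation property in $\mathbb{G}$. For a general diffusion, we prove that the number needed is bounded in terms of the dimension and the ellipticity, but that it can be arbitrarily large. Thus Barlow's conjecture and Tsirelson's theorem on triple points both fail for measurable coefficients: any finite number of disjoint domains can have the same elliptic measure. The examples come from the solution of an inverse problem. On a uniform domain, every doubling measure which decays faster than $r^{d-2}$ by a power is an elliptic measure. Under the capacity density condition, this characterizes elliptic measures up to bounded factors.

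\smallskip
\noindent\textbf{Key words.} Progressive enlargement of filtration, martingale representation property, honest time, market completion, elliptic measure, triple points.

\smallskip
\noindent\textbf{MSC class.} 60G44, 60G07, 60J60, 31B15, 35J25, 91G40.

\section{Introduction}

A default time $\tau$ is usually brought into a market model by enlarging the market filtration $\mathbb{F}$ progressively into a filtration $\mathbb{G}$. If $\mathbb{F}$ has the martingale representation property, one wants to know how many martingales must be added to recover this property in $\mathbb{G}$. This is the number of new assets required to complete the market. Jeanblanc and Song \cite{JS} raise the question of such a completion and identify the gap between $\G_{\tau-}$ and $\G_\tau$ as the main obstacle. For an honest time, the results of \cite{barlow,J,JS} show that it is the only one. Later works \cite{CDV,CA} remove the assumptions on $\mathbb{F}$, but they leave the size of the gap undetermined.

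This size is known when $\mathbb{F}$ is Brownian. Barlow conjectured that the gap at an honest time then consists of at most one event. His conjecture was proved in \cite{BEKSY} by the method of Tsirelson \cite{T}, and it follows that two additional martingales suffice \cite[Theorem 6.3]{JS}. The analytic form of this fact is Tsirelson's solution of a problem of Bishop \cite{bishop}: the harmonic measures of three disjoint domains of $\R^d$ cannot be mutually absolutely continuous on a set of positive measure. Tolsa and Volberg \cite{TV} gave a proof by blow-up, and the blow-up method extends to coefficients of vanishing mean oscillation \cite{AM}.

The representation property alone does not bound the gap, as Walsh's Brownian motion shows. But that process lives on a space with a branch point. We consider here non-degenerate diffusions on $\R^d$, with generator $\mathrm{div}(a\nabla)$, where $d\geq3$ and $a$ is a measurable scalar function with values in $[1,\Lambda]$. Their filtrations have the representation property with respect to a $d$-dimensional Brownian motion. We obtain three results.

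First, the representation property survives every last passage time, with at most $N(d,\Lambda)<\infty$ additional martingales. Moreover $N(d,\Lambda)=2$ when $\Lambda$ is close to $1$ (Theorem \ref{upper} and Corollary \ref{finite}).

Second, no bound independent of $\Lambda$ exists. For every $k$, we construct a diffusion for which $k$ disjoint domains have the same boundary and the same elliptic measure, and a last passage time which requires at least $k$ additional martingales (Theorems \ref{lakes} and \ref{many}). So uniform ellipticity is not enough for Barlow's conjecture or for Tsirelson's theorem.

Third, and this is the source of the examples, we determine which measures are elliptic measures. On any bounded uniform domain, a doubling measure $\mu$ with $\mu(B_r)\leq C(r/R)^{d-2+\alpha}\mu(B_R)$ for some $\alpha>0$ is the elliptic measure of a scalar coefficient $a$ (Theorem \ref{inverse}). These conditions are also necessary when the domain satisfies the capacity density condition (Corollary \ref{charac}). In the half-plane, a prescribed doubling measure can be obtained by a quasiconformal change of variables, following Caffarelli, Fabes and Kenig \cite{CFK}. Operators whose elliptic measure is comparable to Hausdorff measure have been built on particular planar fractals by David and Mayboroda \cite{DM} and by Perstneva \cite{P}. To our knowledge, no general result was available in dimension $d\geq 3$.

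The proof of Theorem \ref{inverse} first solves the problem on a resistor network, which is a hyperbolic filling of the boundary in the sense of \cite{BP}. The network is then reproduced inside the domain by thin conductors. Such conductors are a familiar device in homogenization \cite{CS}, where the contrast tends to infinity and the network appears as a limit. Here the contrast must stay finite, and an error repeated at infinitely many scales would destroy absolute continuity. We remove the errors exactly, by adjusting all the resistances at once with a fixed point argument.

Our upper bound concerns last passage times. We do not know whether it holds for all honest times, nor how fast $N(d,\Lambda)$ grows. Section \ref{gap} translates the problem into one about elliptic measures, and Section \ref{bound} proves the upper bound. Section \ref{construction} solves the inverse problem, and Section \ref{examples} gives the examples. Two elementary geometric verifications are placed in the Appendix.

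\section{Preliminary results}

\subsection{Diffusions in divergence form}\label{diff}

Throughout, $d\geq3$. A \emph{conductivity} is a positive Borel function $a$ on $\R^d$ whose \emph{contrast} $\sup a/\inf a$ is finite. Multiplying $a$ by a constant only changes the unit of time, so a conductivity of contrast at most $\Lambda$ may be assumed to take values in $[1,\Lambda]$. Let $(X,\PP_x)$ be the diffusion with generator $\mathrm{div}(a\nabla)$. We use the following classical facts \cite{stroock,FOT}, in which the constants depend only on $d$ and $\Lambda$.

The process is continuous, strong Markov, and symmetric with respect to Lebesgue measure. Its transition density has two-sided Gaussian bounds, and its Green function is at most $C|x-y|^{2-d}$. The density at time $1$ of the process killed on leaving $B(0,8)$ is bounded below on $\overline B(0,4)\times \overline B(0,4)$. Bounded harmonic functions are continuous, and non-negative ones satisfy the Harnack inequality. The irregular points of a closed set form a polar set.

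Let $\mathbb{F}$ be the usual augmentation of the filtration of $X$, under an initial law with a density. Let $M^X$ be the martingale part in Fukushima's decomposition of $X$. Then $W=\int(2a(X))^{-1/2}dM^X$ is a $d$-dimensional Brownian motion, and every $\mathbb{F}$-local martingale null at the origin is a stochastic integral with respect to $W$ \cite{lejay,BPS}. As in \cite{JS}, we denote this property by \mrt$(\mathbb{F},W)$.

\subsection{Elliptic measures}

Let $\Omega$ be a bounded domain, that is, a bounded connected open set. Its \emph{elliptic measure} $\omega_\Omega^x$ is the law under $\PP_x$ of the exit point from $\Omega$. By the Harnack inequality, the measures $\omega^x_\Omega$, $x\in\Omega$, are pairwise comparable.

Call \emph{source} a bounded probability density $\psi$ with compact support in $\Omega$, and set $\omega_\Omega^\psi=\int\psi(x)\omega^x_\Omega\,dx$. The Green potential of $\psi$ is the non-negative function $u\in H^1_0(\Omega)$ which solves $-\mathrm{div}(a\nabla u)=\psi$ in $\Omega$. We extend it by zero. Then
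\begin{equation}\label{riesz}
\int a\nabla u\cdot\nabla\varphi=\int\psi\varphi-\int\varphi\,d\omega^\psi_\Omega,\qquad \varphi\in C_c^\infty(\R^d).
\end{equation}
Indeed, $\varphi^*(x)=\int\varphi\,d\omega^x_\Omega$ is the weak solution with $\varphi-\varphi^*\in H^1_0(\Omega)$. It suffices to add the identities $\int a\nabla u\cdot\nabla\varphi^*=0$ and $\int a\nabla u\cdot\nabla(\varphi-\varphi^*)=\int\psi(\varphi-\varphi^*)$.

We say that finitely many measures \emph{overlap} if they have a common non-zero minorant. This depends only on their null sets. For elliptic measures, it does not depend on the starting points or on the sources.

\subsection{Last passage times}

Let $D$ be a bounded open set and $K\subset D$ a compact set. Let $\zeta$ be the exit time from $D$. A \emph{last passage time} is a time of the form
$$
\tau=\sup\{t<\zeta:\ X_t\in K\},\qquad \sup\emptyset=0 .
$$
It is honest. We work under the probability $\Q$ for which $X_0$ is uniformly distributed on $D$. Let $\mathbb{G}$ be the smallest filtration satisfying the usual conditions which contains $\mathbb{F}$ and makes $\tau$ a stopping time. Up to null sets,
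$$
\G_{\tau-}=\sigma(\tau,\ X_{\cdot\wedge\tau}),\qquad \G_\tau=\bigcap_{\epsilon>0}\sigma(\tau,\ X_{\cdot\wedge(\tau+\epsilon)}).
$$

If $S$ is an $\mathbb{F}$-stopping time, then almost surely on $\{0<S<\zeta,\ X_S\in K\}$ the point $X_S$ is regular for $K$, so that $\tau>S$. Hence $\tau$ avoids the $\mathbb{F}$-stopping times on $\{\tau>0\}$. Consequently, for a bounded $\xi\in\G_\tau$, the $\mathbb{G}$-compensator of $\xi\ind_{\{\tau>0\}}\ind_{[\tau,\infty)}$ is continuous. We denote the compensated process by $Y^\xi$.

Since $\tau$ is honest, $W$ is a $\mathbb{G}$-semimartingale. Let $\widetilde W$ be its martingale part, which is continuous. The representation theorem for honest times (\cite[Theorem 6.2]{JS}, see also \cite[Th\'eor\`eme 5.12]{J}) states that every bounded $\mathbb{G}$-martingale $Z$ has the form
\begin{equation}\label{repr}
Z=Z_0+\int J\cdot d\widetilde W+Y^\xi,\qquad \xi=\Delta Z_\tau,
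\end{equation}
with $J$ predictable.

\section{The gap between $\G_{\tau-}$ and $\G_\tau$}\label{gap}

We measure the gap by the conditional multiplicity of \cite{BEKSY}.

\begin{definition}
The multiplicity $m(\tau)$ is the supremum of the integers $k$ for which there exist disjoint events $E_1,\dots,E_k\in\G_\tau$ such that
\begin{equation}\label{mult}
\Q\big[\tau>0,\ \min_i\Q[E_i|\G_{\tau-}]>0\big]>0 .
\end{equation}
\end{definition}

\begin{Lemma}\label{count}
Suppose $\Q[\tau>0]>0$. Then $m(\tau)$ is the least dimension of a $\mathbb{G}$-local martingale $Y$ such that \mrt$(\mathbb{G},(\widetilde W,Y))$ holds.
\end{Lemma}

\proof
Suppose $m(\tau)=k<\infty$. Up to null sets, $\G_\tau$ is generated by one real random variable. On $\{\tau>0\}$, the conditional law of this variable given $\G_{\tau-}$ is carried by at most $k$ points. Ordering these points gives a partition $E_1,\dots,E_k$ of $\{\tau>0\}$ such that every bounded $\xi\in\G_\tau$ equals $\sum_iH^i_\tau\ind_{E_i}$ on $\{\tau>0\}$, with bounded predictable processes $H^i$. Then $Y^\xi=\sum_i\int H^i\,dY^{\ind_{E_i}}$. By (\ref{repr}), $\widetilde W$ and the $k$ martingales $Y^{\ind_{E_i}}$ represent all bounded martingales. They therefore represent all local martingales \cite[Lemma 2.3]{JS}.

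Conversely, suppose that $(\widetilde W,Y)$ has the representation property, with $Y$ of dimension $n$, and let $E_1,\dots,E_k$ satisfy (\ref{mult}). Represent the martingales $Y^{\ind_{E_i}}$ and take their jumps at $\tau$. We obtain a $\G_{\tau-}$-measurable $k\times n$ matrix $H$ with $(\ind_{E_i})_i=H\,\Delta Y_\tau$ on $\{\tau>0\}$. On the event in (\ref{mult}), the range of $H$ contains the $k$ basis vectors. Hence $n\geq k$. \ok

\begin{Theorem}\label{reduction}
\begin{enumerate}
\item[(i)] If $m(\tau)\geq k$, there exist $k$ disjoint bounded domains whose elliptic measures overlap.
\item[(ii)] Let $O_1,\dots,O_k$ be distinct components of $D\setminus K$. If their elliptic measures charge $\partial D$, and if the restrictions of these measures to $K$ overlap, then $m(\tau)\geq k$.
\end{enumerate}
\end{Theorem}

\proof
The proof is by time reversal.

\step Let $\widehat\Q$ be the measure $\ind_{\{0<\tau<t<\zeta\}}\,\Q\otimes dt$, normalized to be a probability. Its first marginal is equivalent to the restriction of $\Q$ to $\{\tau>0\}$, so it can be used to test (\ref{mult}). Consider the two reversed paths
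$$
\beta=(X_{t-s})_{0\leq s\leq t-\tau},\qquad \pi=(X_{\tau-s})_{0\leq s\leq\tau}.
$$
The path $\pi$, with its duration, generates $\G_{\tau-}$. Put $T=\inf\{s\geq 0:X_s\in K\}$ and $h(y)=\PP_y[\zeta<T]$. Apply the Markov property at $t$, then the symmetry of the killed process on $[0,t]$, and then the strong Markov property of the reversed path at its hitting time of $K$. For non-negative functionals $\Phi,\Psi$, this gives
\begin{equation}\label{reversal}
\widehat\Q[\Phi(\beta)\Psi(\pi)]=c\int_Dh(y)\,\PP_y\big[\Phi(X|_{[0,T]})\,\overline\Psi(X_T);\ T<\zeta\big]\,dy,
\end{equation}
where $c$ is a constant and $\overline\Psi(z)=\int_0^\infty\PP_z[\Psi(X|_{[0,r]});\,r<\zeta]\,dr$. Thus $\beta$ and $\pi$ are conditionally independent given $X_\tau$. Moreover, the law of $\beta$ is equivalent to that of the diffusion started with the density $h$, restricted to $\{T<\zeta\}$ and stopped at $T$.

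\step Let us prove (ii). Let $E_i$ be the event that $X$ lies in $O_i$ just after $\tau$. It belongs to $\G_\tau$, and it means that $\beta$ starts in $O_i$. As $h>0$ on $O_i$, formula (\ref{reversal}) shows that $\widehat\Q[E_i,\ X_\tau\in\cdot\,]$ is equivalent to the restriction of $\omega_{O_i}$ to $K$. These $k$ measures overlap. Since $\widehat\Q[E_i|\G_{\tau-}]=\widehat\Q[E_i|X_\tau]$, condition (\ref{mult}) holds.

\step Let us prove (i). Take $E_1,\dots,E_k$ satisfying (\ref{mult}). By conditional independence, we may realize $\pi$ as a function of $X_\tau$ and of a uniform variable $U$ independent of $\beta$. For every $j$, on the set where $\beta$ lasts longer than $1/j$, the event $E_i$ coincides almost surely with an event $E_{i,j}$ determined by $U$ and by the final portion of $\beta$ of duration $1/j$. Replace $E_i$ by $\liminf_jE_{i,j}$, and remove the null intersections between these events.

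By Fubini's theorem, we can fix the value of $U$ so as to obtain disjoint events $E'_1,\dots,E'_k\subset\{T<\zeta\}$ for the diffusion, with two properties. They are invariant under the shifts by times $s<T\wedge\zeta$. And the measures
$$
\nu_i=\int_D h(y)\,\PP_y[E'_i,\ X_T\in\cdot\,]\,dy
$$
overlap.

The functions $v_i(y)=\PP_y[E'_i]$ are harmonic in $D\setminus K$, hence continuous, and their sum is at most $1$. The open sets $\{v_i>1/2\}$ are therefore disjoint. By martingale convergence, $v_i(X_s)\to\ind_{E_i'}$ as $s\uparrow T\wedge\zeta$. So, on $E'_i$, the path stays in one component of $\{v_i>1/2\}$ from some rational time until $T$. By the Markov property, a set which is null for the elliptic measures of all these components is $\nu_i$-null. There are countably many components. We can thus select one for each $i$ so that their elliptic measures overlap. \ok

\section{\mrt\ after a last passage time}\label{bound}

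Let $N(d,\Lambda)$ be the supremum of the number of disjoint bounded domains whose elliptic measures overlap, over all conductivities of contrast at most $\Lambda$. Two complementary half-balls, with $a=1$, show that $N(d,\Lambda)\geq2$.

\begin{Theorem}\label{upper}
$N(d,\Lambda)$ is finite. There exists $\Lambda_d>1$ such that $N(d,\Lambda)=2$ for $\Lambda\leq\Lambda_d$.
\end{Theorem}

\proof
We use a blow-up argument, in the line of \cite{TV}. Let $\Omega_1,\dots,\Omega_k$ be disjoint bounded domains with sources $\psi_i$, potentials $u_i$ and elliptic measures $\omega_i=\omega_{\Omega_i}^{\psi_i}$. Suppose $\omega_i\geq\mu\neq0$ for every $i$. The constants $c,C$ below depend only on $d$ and $\Lambda$.

\step Write $B_r=B(\xi,r)$. For $\mu$-almost every $\xi$, differentiation of measures gives numbers $c_i\geq1$ such that $|\omega_i-c_i\mu|(B_r)=o(\mu(B_r))$ as $r\to0$. Also, for $\mu$-almost every $\xi$, there are arbitrarily small $r$ with $\mu(B_{8r})\leq8^{d+1}\mu(B_r)$. Indeed, otherwise $\mu(B_r)=O(r^{d+1})$, which can hold only on a $\mu$-null set.

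Fix such a point $\xi$ and a number $\theta\in(0,1/2)$. After a dilation of space and multiplication of $\mu$ and of each $(\psi_i,u_i,\omega_i)$ by constants, we may suppose that the sources vanish on $B_8$ and that
\begin{equation}\label{norm}
\mu(B_1)=1,\qquad \mu(B_8)\leq 8^{d+1},\qquad |\omega_i-\mu|(B_8)\leq\theta .
\end{equation}

\step By (\ref{riesz}), $u_i$ is a non-negative subsolution in $B_8$. Take $\varphi\geq0$ equal to $1$ on $B_1$ and supported in $B_{5/4}$. With Caccioppoli's inequality, we obtain
\begin{equation}\label{low}
\tfrac12\leq\omega_i(B_1)\leq C\|\nabla u_i\|_{L^2(B_{5/4})}\leq C\|u_i\|_{L^2(B_{3/2})}.
\end{equation}

\step Suppose $|B_2\setminus\Omega_i|\geq b>0$. From any point of $\overline B_4\cap\Omega_i$, the diffusion leaves $\Omega_i$ before leaving $B_8$ with probability at least $cb$. Hence the probability of reaching $\overline B_4$ from the source before leaving $\Omega_i$ is at most $\omega_i(B_8)/(cb)$. The Green function is bounded by $C$ on $\partial B_4\times B_2$. By the strong Markov property,
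\begin{equation}\label{up}
\sup_{B_2}u_i\leq Cb^{-1}\omega_i(B_8)\leq Cb^{-1}.
\end{equation}
For all indices but at most one, we may take $b=|B_2|/2$. For these indices, (\ref{low}) and (\ref{up}) give $|\Omega_i\cap B_2|\geq c$. As the domains are disjoint, $k\leq C$. Note that, if $k\geq2$, (\ref{up}) now also holds for the remaining index, with $b=c$.

\step Suppose that $k=3$ is possible along a sequence $\Lambda_n\downarrow1$. Use (\ref{norm}) with $\theta_n\to0$. By (\ref{up}) and Caccioppoli's inequality, along a subsequence the $u_i$ converge weakly in $H^1(B_{7/4})$ and strongly in $L^2(B_{7/4})$. The limits $w_i\geq0$ are non-zero by (\ref{low}), and $w_iw_j=0$ for $i\neq j$. By (\ref{riesz}) and (\ref{norm}), $w_1-w_2$ is harmonic for the Laplacian. It vanishes on $\{w_3>0\}$, which has positive volume, so it vanishes identically. Then $w_1=w_2=0$, a contradiction. \ok

\medskip
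Lemma \ref{count} and Theorems \ref{reduction} and \ref{upper} together give the representation theorem.

\begin{Cor}\label{finite}
For every conductivity of contrast at most $\Lambda$ and every last passage time, \mrt$(\mathbb{G},(\widetilde W,Y))$ holds for some martingale $Y$ of dimension at most $N(d,\Lambda)$. If $\Lambda\leq\Lambda_d$, dimension two is enough.
\end{Cor}

\section{Diffusions with a given elliptic measure}\label{construction}

In this section, $\Omega$ is a bounded domain, $\delta(x)$ is the distance from $x$ to $\partial\Omega$, and $\mu$ is a probability measure with support $\partial\Omega$.

\begin{assumption}\label{hyp}
There are positive constants $c_0,C_0,\alpha$ such that the following holds for all $\xi\in\partial\Omega$ and $0<r\leq R\leq\mathrm{diam}\,\Omega$.
\begin{enumerate}
\item[(i)] Some point $x\in\Omega\cap B(\xi,r)$ satisfies $\delta(x)\geq c_0r$.
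\item[(ii)] For every $b$ there exists $b'$ such that any $x,y\in\Omega$ with $|x-y|\leq b\min(\delta(x),\delta(y))$ are joined in $\Omega$ by a curve of length at most $b'\delta(x)$, on which $\delta\geq\delta(x)/b'$.
\item[(iii)] $\mu(B(\xi,2r))\leq C_0\,\mu(B(\xi,r))$.
\item[(iv)] $\mu(B(\xi,r))\leq C_0(r/R)^{d-2+\alpha}\mu(B(\xi,R))$.
\end{enumerate}
\end{assumption}

Conditions (i) and (ii) are the corkscrew and Harnack chain conditions. A domain which satisfies them is called \emph{uniform}.

\begin{Theorem}\label{inverse}
Under Assumption \ref{hyp}, there exist a conductivity $a$ and a source $\psi$ such that $\omega^\psi_\Omega=\mu$. In particular, $\omega^x_\Omega$ is comparable to $\mu$ for every $x\in\Omega$.
\end{Theorem}

The proof occupies Subsections \ref{network} to \ref{fixed}. We normalize $\mathrm{diam}\,\Omega=1/2$.

\subsection{A resistor network}\label{network}

Let $M\geq10$ be an integer and $r_n=M^{-n}$. The vertices $v$ of generation $n$ correspond to the points $\xi_v$ of a maximal $r_n$-separated subset of $\partial\Omega$. We write $n(v)=n$ and $r_v=r_n$. Generation $0$ has a single vertex $o$. There is an edge $e=(v,w)$ when $n(w)=n(v)+1$ and $|\xi_v-\xi_w|\leq3r_v$. We then call $v$ a parent of $w$. Every vertex other than $o$ has at least one parent, and the number of its parents is bounded in terms of $d$ only.

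\begin{Lemma}\label{flow}
If $M$ is large enough, there exist positive masses $m_v$ and flows $F_e$ with the following properties.
\begin{enumerate}
\item[(i)] $m_o=1$. The total flow out of $v$ is $m_v$, and so is the total flow into $v$ if $v\neq o$.
\item[(ii)] $m_v\asymp\mu(B(\xi_v,r_v))$, and $\sum_{n(v)=n}m_v\delta_{\xi_v}$ converges weakly to $\mu$.
\item[(iii)] Put $V_v=m_vr_v^{2-d}$. For every edge $e=(v,w)$, we have $V_w\leq V_v/2$ and $F_e\asymp m_w\asymp m_v$.
\end{enumerate}
\end{Lemma}

\proof
Fix a generation $n'$, and move the mass of $\mu$ to nearest vertices of this generation. Then move it towards $o$, each vertex dividing its mass equally among its parents. Let $m_v$ and $F_e$ be the masses which pass through $v$ and $e$. Then (i) holds for the generations below $n'$.

A mass which has reached generation $n$ has travelled at most $4r_n$. Hence $m_v\leq\mu(B(\xi_v,5r_v))$. The mass starting in $B(\xi_v,r_v)$ reaches generation $n(v)+1$ at children of $v$. Hence $m_v\geq c\mu(B(\xi_v,r_v))$, with $c$ independent of $M$. Let $n'\to\infty$ along a diagonal subsequence. We obtain (i) and (ii), with constants independent of $M$.

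By Assumption \ref{hyp} (iii) and (iv), $V_w/V_v\leq CM^{-\alpha}$ with $C$ independent of $M$. We fix $M$ so that this is at most $1/2$. The comparisons in (iii) follow from doubling. \ok

\subsection{Conductors and gates}

From now on, $M$ is fixed. By Assumption \ref{hyp} (i), choose for each $w\neq o$ a point $x_w\in\Omega\cap B(\xi_w,r_w)$ with $\delta(x_w)\geq c_0r_w$. We may suppose $c_0\leq1$. The sets
$$
R^0_v=\{x\in\Omega:\ |x-\xi_v|\leq4r_v,\ \delta(x)\geq c_0r_v/M\}
$$
cover $\Omega$, and $x_w\in R_v^0\cap R^0_w$ for every edge $(v,w)$. Put
$$
A_v(b)=\{x\in\Omega:\ |x-\xi_v|<br_v,\ \delta(x)>r_v/b\}.
$$
By Assumption \ref{hyp} (ii), for a large constant $C_1$ the set $R^0_v$ lies in a single component $R_v$ of $A_v(C_1)$. Increasing $C_1$, we also have $B(x_w,r_v/C_1)\subset R_v\cap R_w$ for every edge $(v,w)$. Let $N_v=A_v(2C_1)$ and $N'_v=A_v(4C_1)$.

Call two vertices \emph{close} if $N'_v$ meets $N'_{v'}$. Each vertex is close to a bounded number of others, and close vertices have comparable values of $r$, $m$ and $V$. Close vertices are also joined in the network by a path of bounded length. To see this, replace each of them repeatedly by a nearest parent. After a bounded number of steps, we reach the root or two vertices of the same generation $j+1$ at distance at most $2r_j$. The latter have a common parent.

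We now introduce a small parameter $\eta$. Constants written $C$ or $c$ do not depend on $\eta$, whereas $C_\eta$ may. None of them depends on the vertices, or on the parameters $\epsilon$ and $t$ introduced below. The next lemma, which uses $d\geq3$, is proved in Appendix \ref{appA}.

\begin{Lemma}\label{wiring}
For small $\eta$, there exist compact sets $\Gamma_v$ (the conductors) and closed rectangular boxes $G_e$ (the gates) with the following properties.
\begin{enumerate}
\item[(i)] The conductors are pairwise disjoint, and so are the gates. For $e=(v,w)$, the gate $G_e$ meets $\Gamma_v$ and $\Gamma_w$ in two opposite faces and meets no other conductor. The conductor $\Gamma_v$ and the gates meeting it lie in $N_v$, at distance at least $cr_v$ from $\partial N_v$.
\item[(ii)] $\Gamma_v$ and $\Gamma_v\cup G_e\cup\Gamma_w$ are closures of Lipschitz domains. Up to translation and dilation by $r_v$, the conductors and gates meeting $N'_v$ form one of finitely many configurations.
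\item[(iii)] $R_v$ is covered by non-overlapping cubes of side $\eta r_v$ contained in $N_v$. A proportion at least $c$ of each of these cubes lies in $\Gamma_v$.
\end{enumerate}
\end{Lemma}

Let $\mathcal{N}$ be the union of the conductors and gates. Choose a partition of unity $(\phi_v)$ on $\Omega$ such that $\phi_v$ is supported in $N_v$ and $|\nabla\phi_v|\leq C_\eta/r_v$. We require $\phi_v$ to be $1$ on $\Gamma_v$, to decrease affinely from $1$ to $0$ across each gate meeting $\Gamma_v$, and to vanish on the rest of $\mathcal{N}$. To obtain it, extend these values to a non-negative Lipschitz function supported in $N_v$, add $\mathrm{dist}(\cdot,\mathcal{N})/r_v$ times a cut-off function of $R_v$ in $N_v$, and normalize by the sum over $v$. Set
$$
\bar u=\sum_vV_v\phi_v,\qquad \lambda_v=V_vr_v^{(d-2)/2}.
$$
Since $\sum_v\lambda_v^2=\sum_vm_vV_v\leq\sum_n2^{-n}$, we have $\bar u\in H^1_0(\Omega)$.

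For $e=(v,w)$, define
$$
\gamma_e=\int_{G_e}|\nabla\phi_v|^2,\qquad t_e^0=\frac{F_e}{\gamma_e(V_v-V_w)}.
$$
By Lemmas \ref{flow} and \ref{wiring}, $C_\eta^{-1}\leq t^0_e\leq C_\eta$. Let $\mathcal{T}=\prod_e[\frac12t^0_e,\frac32t^0_e]$. For $t\in\mathcal{T}$ and a small $\epsilon>0$, consider the conductivity
$$
a=\epsilon^{-1}\ \mbox{ on the conductors},\qquad a=t_e\ \mbox{ on } G_e,\qquad a=\epsilon\ \mbox{ elsewhere}.
$$

\subsection{A constrained problem}

Let $u$ minimize $\int a|\nabla u|^2$ among the functions of $H^1_0(\Omega)$ whose mean on $\Gamma_v$ is $V_v$ for every $v$. This affine space is closed and contains $\bar u$, so $u$ exists and is unique. It satisfies
\begin{equation}\label{euler}
\int a\nabla u\cdot\nabla g=0\quad\mbox{for every } g\in H^1_0(\Omega)\mbox{ with mean zero on all conductors}.
\end{equation}
We write $\|\cdot\|_A$ for the norm of $L^2(A)$, and $\|\cdot\|$ for that of $L^2(\Omega)$.

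\begin{Lemma}\label{local}
Fix $\eta$ small enough. Then, for all small $\epsilon$, all $t\in\mathcal{T}$ and all edges $e=(v,w)$,
$$
\|\nabla u\|_{N_v}\leq C_\eta\lambda_v,\qquad \|\nabla(u-\bar u)\|_{G_e}\leq C_\eta\,\epsilon\,\lambda_v .
$$
\end{Lemma}

\proof
Put $z_v=\|\nabla u\|_{N_v}/\lambda_v$. Let $z_v^*$ be the maximum of $z$ over the vertices reached from $v$ by at most four steps between close vertices. By Lemma \ref{wiring} (ii), the extension operators and Poincar\'e inequalities used in the first two steps have constants $C_\eta$.

\step \emph{Conductors.} Extend the restriction of $u-V_v$ to $\Gamma_v$ into a function $g_v$ supported in $N_v$. We take the support so near to $\Gamma_v$ that it meets no other conductor, and no gate except those attached to $\Gamma_v$. Since $u-V_v$ has mean zero on $\Gamma_v$, we can have $\|\nabla g_v\|\leq C_\eta\|\nabla u\|_{\Gamma_v}$. Use $g_v$ in (\ref{euler}). As $a\leq C_\eta$ outside the conductors,
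$$
\epsilon^{-1}\|\nabla u\|^2_{\Gamma_v}\leq C_\eta\|\nabla u\|_{N_v}\|\nabla u\|_{\Gamma_v}.
$$
Hence
\begin{equation}\label{cond}
\|\nabla g_v\|\leq C_\eta\,\epsilon\,\lambda_vz_v .
\end{equation}

\step \emph{Gates.} For $e=(v,w)$, the function $u-\bar u-g_v-g_w$ vanishes on $\Gamma_v\cup\Gamma_w$. Extend its restriction to $G_e$ into a function $g_e$ supported in $N_v\cap N_w$, which vanishes on the rest of $\mathcal{N}$ and satisfies $\|\nabla g_e\|\leq C_\eta\|\nabla g_e\|_{G_e}$. For this, apply the extension operator of $\Gamma_v\cup G_e\cup\Gamma_w$ and cut off near $G_e$. By (\ref{euler}),
$$
t_e\int_{G_e}\nabla u\cdot\nabla g_e=-\epsilon\int_{\Omega\setminus\mathcal{N}}\nabla u\cdot\nabla g_e .
$$
On $G_e$, the vector $\nabla\bar u$ is constant and normal to the two end faces, where $g_e=0$. So $\int_{G_e}\nabla\bar u\cdot\nabla g_e=0$. Substituting $u=\bar u+g_v+g_w+g_e$ on $G_e$ and using (\ref{cond}), we find
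\begin{equation}\label{gate}
\|\nabla g_e\|+\|\nabla(u-\bar u)\|_{G_e}\leq C_\eta\,\epsilon\,\lambda_v(z_v+z_w).
\end{equation}

\step \emph{The remaining region.} Let $\tilde u=\bar u+\sum_vg_v+\sum_eg_e$, a locally finite sum. The function $p=u-\tilde u$ vanishes on $\mathcal{N}$. By (\ref{cond}) and (\ref{gate}),
$$
\|\nabla\tilde u\|_{N'_{v'}}\leq C_\eta\lambda_v(1+\epsilon z_v^*)\quad\mbox{for $v'$ close to $v$}.
$$
Take $\chi$ equal to $1$ on $N_v$, supported in $N'_v$, with $|\nabla\chi|\leq C/r_v$. Use $\chi^2p$ in (\ref{euler}). Only the region where $a=\epsilon$ contributes, so $\epsilon$ cancels and
$$
\|\nabla p\|_{N_v}\leq C\|\nabla\tilde u\|_{N'_v}+Cr_v^{-1}\|p\|_{N'_v}.
$$
The set $N'_v$ is covered by the $R_{v'}$ with $v'$ close to $v$. Poincar\'e's inequality on the cubes of Lemma \ref{wiring} (iii) gives $\|p\|_{R_{v'}}\leq C\eta r_v\|\nabla p\|_{N_{v'}}$. Altogether,
\begin{equation}\label{iter}
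z_v\leq C_\eta+(C\eta+C_\eta\epsilon)\,z_v^* .
\end{equation}

\step \emph{Iteration.} There is a constant $C_2\geq1$, independent of $\eta$ and $\epsilon$, such that $\lambda_{v'}\geq\lambda_v/C_2$ for all the vertices $v'$ involved in $z_v^*$. Choose $\eta$, and then $\epsilon$, so that the coefficient of $z_v^*$ in (\ref{iter}) is at most $1/(2C_2)$. Since $z_{v'}\leq\|\nabla u\|/\lambda_{v'}$, iterating $j$ times gives
$$
z_v\leq2C_\eta+2^{-j}\|\nabla u\|/\lambda_v .
$$
Let $j\to\infty$. This proves the first estimate, and (\ref{gate}) gives the second. \ok

\subsection{From the network to an exact solution}\label{fixed}

We now fix $\eta$ and finish the proof of Theorem \ref{inverse}.

\step Define the flux from $v$ to $v'$ by
$$
f_{vv'}=\int a\nabla u\cdot(\phi_{v'}\nabla\phi_v-\phi_v\nabla\phi_{v'}).
$$
It is antisymmetric, and it vanishes unless $v$ and $v'$ are close. As $\sum_{v'}\phi_{v'}=1$,
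\begin{equation}\label{div}
\sum_{v'}f_{vv'}=\int a\nabla u\cdot\nabla\phi_v .
\end{equation}
The integrand of $f_{vv'}$ vanishes on $\mathcal{N}$, except on a gate $G_e$ joining $v$ to $v'$, where it equals $t_e\nabla u\cdot\nabla\phi_v$. Write
$$
f_{vv'}=t_e\gamma_e(V_v-V_{v'})+\rho_{vv'},
$$
the first term being absent if no edge joins $v$ and $v'$. By Lemma \ref{local}, $|\rho_{vv'}|\leq C_\eta\epsilon\,m_v$.

\step For each unordered pair of close vertices, fix a path of bounded length which joins them in the network. Send the amount $\rho_{vv'}$ from $v$ to $v'$ along this path. Let $\varrho_e(t)$ be the resulting net flow on the edge $e$. Each edge is used a bounded number of times, so $|\varrho_e(t)|\leq C_\eta\epsilon F_e$. Fix $\epsilon$ so that this is at most $F_e/2$. Then
$$
\Theta(t)_e=\frac{F_e-\varrho_e(t)}{\gamma_e(V_v-V_w)},\qquad e=(v,w),
$$
defines a map from $\mathcal{T}$ into $\mathcal{T}$.

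This map is continuous for the product topology. Indeed, if $t$ converges coordinatewise, the conductivities converge almost everywhere and stay between fixed positive bounds, so the minimizers converge in $H^1_0(\Omega)$. By the Schauder--Tychonoff theorem, $\Theta$ has a fixed point. We take $t$ to be such a point. Then $t_e\gamma_e(V_v-V_w)+\varrho_e=F_e$ for every edge. In other words,
\begin{equation}\label{loops}
\mbox{$f-F$ is a sum of circulations, one for each pair of close vertices.}
\end{equation}
The circulation of the pair $\{v,v'\}$ has size $|\rho_{vv'}|$ and runs around a loop of bounded length.

\step By (\ref{div}), (\ref{loops}) and Lemma \ref{flow} (i), $\int a\nabla u\cdot\nabla\phi_v$ equals $1$ for $v=o$ and $0$ otherwise. Let $g\in C_c^\infty(\Omega)$, and let $\langle g\rangle_v$ be its mean on $\Gamma_v$. Applying (\ref{euler}) to $g-\sum_v\langle g\rangle_v\phi_v$, we get $\int a\nabla u\cdot\nabla g=\langle g\rangle_o$. So $u$ is the Green potential of the source $\psi=\ind_{\Gamma_o}/|\Gamma_o|$.

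\step It remains to identify $\omega^\psi_\Omega$. Let $\varphi\in C_c^\infty(\R^d)$ and $\bar\varphi=\sum_v\varphi(\xi_v)\phi_v$. The function $\varphi-\bar\varphi$ has a bounded gradient and is $O(\delta)$, so it belongs to $H^1_0(\Omega)$. Therefore
$$
\int a\nabla u\cdot\nabla\varphi=\int\psi\varphi-\varphi(\xi_o)+\int a\nabla u\cdot\nabla\bar\varphi .
$$
The last integral equals $\frac12\sum_{v,v'}(\varphi(\xi_v)-\varphi(\xi_{v'}))f_{vv'}$. This series converges absolutely, because generation $n$ contributes $O(r_n)$. The same bound applies to the circulations in (\ref{loops}), and each of them contributes zero. By Lemma \ref{flow} (i) and (ii), the integral is thus
$$
\sum_{e=(v,w)}F_e\big(\varphi(\xi_v)-\varphi(\xi_w)\big)=\varphi(\xi_o)-\int\varphi\,d\mu .
$$
Comparing with (\ref{riesz}), we conclude that $\omega^\psi_\Omega=\mu$. \ok

\subsection{A characterization}

A domain satisfies the \emph{capacity density condition} if the Newtonian capacity of $\overline B(\xi,r)\setminus\Omega$ is at least $cr^{d-2}$, for all $\xi\in\partial\Omega$ and $r\leq\mathrm{diam}\,\Omega$.

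\begin{Cor}\label{charac}
Let $\Omega$ be a bounded uniform domain satisfying the capacity density condition, and let $\mu$ be a probability measure with support $\partial\Omega$. Then $\mu$ is comparable to the elliptic measure of some conductivity if and only if it satisfies Assumption \ref{hyp} (iii) and (iv).
\end{Cor}

\proof
Sufficiency is Theorem \ref{inverse}. Necessity follows from the standard boundary estimates on such domains (see \cite{AHMT}). Let $G_\Omega$ be the Green function, and let $x_{\xi,r}$ be a point as in Assumption \ref{hyp} (i). These estimates state that $\omega^x_\Omega$ is doubling and that, for small $r\leq R$ and some $\alpha>0$,
$$
\omega^x_\Omega(B(\xi,r))\asymp r^{d-2}G_\Omega(x,x_{\xi,r}),\qquad G_\Omega(x,x_{\xi,r})\leq C(r/R)^\alpha G_\Omega(x,x_{\xi,R}).
$$
This gives (iv). \ok

\begin{rem}\rm
The estimates just quoted also hold for matrix coefficients. So, on these domains, uniformly elliptic matrices produce no more elliptic measures than scalar conductivities do, up to bounded factors.
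\end{rem}

\section{Examples with a large gap}\label{examples}

\subsection{Many domains with one elliptic measure}

We need a quantitative version of the lakes of Wada. It is constructed in Appendix \ref{appB}.

\begin{Lemma}\label{wada}
For every $k\geq2$, there exist disjoint bounded domains $\Omega_1,\dots,\Omega_k$ in $\R^d$ with the same boundary $K$, and a probability measure $\mu$ with support $K$, such that each pair $(\Omega_i,\mu)$ satisfies Assumption \ref{hyp}.
\end{Lemma}

\begin{Theorem}\label{lakes}
For every $d\geq3$ and $k\geq2$, there exist a conductivity, disjoint bounded uniform domains $\Omega_1,\dots,\Omega_k$ with the same boundary, and sources $\psi_i$ in $\Omega_i$, such that
$$
\omega_{\Omega_1}^{\psi_1}=\dots=\omega_{\Omega_k}^{\psi_k}.
$$
In particular, $N(d,\Lambda)\to\infty$ as $\Lambda\to\infty$.
\end{Theorem}

\proof
Apply Theorem \ref{inverse} to each pair $(\Omega_i,\mu)$ of Lemma \ref{wada}. The elliptic measure of $\Omega_i$ depends only on the values of $a$ in $\Omega_i$. We can therefore combine the $k$ conductivities, and set $a=1$ outside the domains. \ok

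\subsection{Markets which need many additional assets}

\begin{Theorem}\label{many}
For every $d\geq3$ and $k\geq2$, there exist a conductivity and a last passage time $\tau$ with $m(\tau)\geq k$. Thus \mrt$(\mathbb{F},W)$ holds for a $d$-dimensional Brownian motion $W$, whereas \mrt$(\mathbb{G},(\widetilde W,Y))$ fails for every local martingale $Y$ of dimension less than $k$.
\end{Theorem}

\proof
Take the conductivity and the domains of Theorem \ref{lakes}, with common boundary $K$. Choose a closed ball $B_i$ in each $\Omega_i$. Let $D$ be a large open ball containing all the $\overline\Omega_i$, with the $B_i$ removed. The sets $O_i=\Omega_i\setminus B_i$ are components of $D\setminus K$, and their elliptic measures charge $\partial B_i\subset\partial D$.

On $K$, the measures $\omega_{O_i}$ and $\omega_{\Omega_i}$ are equivalent. The first is dominated by the second. Conversely, a path from $B_i$ to $K$ makes a final trip to $K$, avoiding $B_i$, from a slightly larger sphere. Applying the strong Markov property at the successive returns to this sphere shows that $\omega_{O_i}$-null subsets of $K$ are $\omega_{\Omega_i}$-null.

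The restrictions of the $\omega_{O_i}$ to $K$ are therefore all equivalent to $\mu$. We conclude by Theorem \ref{reduction} (ii) and Lemma \ref{count}. \ok

\begin{rem}\rm
The multiplicity is unchanged by an equivalent change of probability. For $k\geq3$, it follows from \cite{BEKSY} that no such change makes $\mathbb{F}$ the filtration generated by $X_0$ and an independent Brownian motion.
\end{rem}

\appendix

\section{Construction of the conductors and gates}\label{appA}

We prove Lemma \ref{wiring}. Let $\ell\geq1$ bound the difference between the generations of close vertices. Let $q-1$ bound the number of vertices close to a given one. Put $P_n=\eta r_n$.

\step Run through the vertices in order of generation. Give a vertex $v$ of generation $n$ an offset $b_v\in(P_n/q)\mathbb{Z}$ which differs, modulo $P_n$, from the offsets of the close vertices already treated. Then the sets $Z_v=b_v+P_n\mathbb{Z}$ of two distinct close vertices are disjoint.

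Let $L_v$ be the union of the edges of those cubes of the lattice $Z_v^d$ which meet $R_v$. It is connected, because $R_v$ is. Every point of $L_v$ has at least $d-1$ coordinates in $Z_v$. Since $2(d-1)>d$, the sets $L_v$ are pairwise disjoint.

\step For an edge $e=(v,w)$, choose a point $p\in Z_v^d$ nearest to $x_w$. Let $p'_i$ be the first element of $Z_w$ greater than $p_i$. For small $\eta$, we have
$$
(p'_1,p_2,\dots,p_d)\in L_v,\qquad (p'_1,\dots,p'_{d-1},p_d)\in L_w .
$$
Join these two points by changing the coordinates $2,\dots,d-1$ in turn from $p_i$ to $p'_i$. Along this polygonal line, the first coordinate stays in $Z_w$ and the last one stays in $Z_v$. It follows that the line meets $L_v$ and $L_w$ only at its ends, meets no other $L_{v'}$, and meets the line of no other edge. Add all its segments except the first one to $L_w$.

\step Let $s_n=P_{n+\ell}/(10q)$ and $\Gamma_v=L_v+[-s_{n(v)},s_{n(v)}]^d$. Thicken the first segment of the line of $e=(v,w)$ in the same way, using $s_{n(w)}$. Let $G_e$ be the part of the resulting box which lies between $\Gamma_v$ and $\Gamma_w$.

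Any two neighbouring lines lie in a common cubic lattice whose mesh is at least ten times the half-widths used. This gives (i) for small $\eta$. Near any point, each of the sets in (ii) is a union of boxes with a common interior point, so it is Lipschitz. All the pieces meeting $N'_v$ are unions of cubes of the lattice $s_{n(v)+\ell}\mathbb{Z}^d$, within a ball of radius $Cr_v$. This gives the finiteness in (ii). Finally, (iii) holds for the cubes of $Z_v^d$ which meet $R_v$, since $s_n/P_n$ does not depend on $\eta$. \ok

\section{Construction of the lakes}\label{appB}

We prove Lemma \ref{wada}. Let $M\geq3k+3$ be a large integer, unrelated to that of Section \ref{construction}. A \emph{cube of generation $n$} is a closed cube of the lattice $M^{-n}\mathbb{Z}^d$. Two cubes are \emph{adjacent} if they share a face of dimension $d-1$. A family of cubes is \emph{connected} if it is connected for this relation.

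\subsection{The colouring}

Each cube will either be grey or have a colour in $\{0,1,\dots,k\}$. In generation $0$, the cube $[0,1]^d$ is grey and the others have colour $0$. The children of a coloured cube inherit its colour.

Index the children of a grey cube $Q$ by $\{0,\dots,M-1\}^d$. For $1\leq i\leq k$, the \emph{$i$-th cross} of $Q$ consists of the children with at least $d-1$ indices equal to $3i$. It has one end on each face of $Q$. Its cubes receive the colour $i$, with one exception: an end stays grey if the cube adjacent to $Q$ across that face has a colour other than $i$. All the other children are grey. We record three properties.

\step \emph{(a) Cubes of different colours do not touch.} Since $d\geq3$, cubes of two different crosses of $Q$ differ by at least $3$ in some index. Only the ends touch $\partial Q$, and an end touches only one neighbour of $Q$. The rule for the ends completes the induction.

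\step \emph{(b) The grey cubes of a given generation which contain a given point $z$ are connected.} Suppose this for generation $n$. If two coordinates of $z$ belong to $M^{-n}\mathbb{Z}$, no cross of a generation $n$ cube contains $z$, and the property passes to the children. Otherwise $z$ lies in one cube, or in two adjacent cubes, of generation $n$. The children of grey cubes which contain $z$, if there are any, then form a block $\{0,1\}^j$. The coloured cubes of the block, if there are any, consist of one cube and some of those adjacent to it. The remaining cubes are connected.

\step \emph{(c) The grey children of a grey cube are connected, and they include the corner children.} The children with at least two indices outside $I=\{3,6,\dots,3k\}$ are grey. They are connected, since $d\geq3$ allows us to bring their indices to $0$ one at a time. From any other grey child, lower by one, in turn, the indices which belong to $I$. This path meets only grey children, and it reaches the previous family.

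\smallskip
Let $K$ be the intersection over $n$ of the unions of the grey cubes of generation $n$. For $1\leq i\leq k$, let $\Omega_i$ be the interior of the union of all cubes of colour $i$. Every grey cube meets $K$ and contains cubes of all the colours $1,\dots,k$. A point outside $K$ is interior to a single colour, by (a). Hence the $\Omega_i$ are disjoint and $\partial\Omega_i=K$. Assumption \ref{hyp} (i) holds, with $x$ the centre of a cross.

\subsection{The Harnack chain condition}

Let $x,y\in\Omega_i$ satisfy $|x-y|\leq b\min(\delta(x),\delta(y))$. Let $n$ be the least integer with $2\sqrt dM^{-n}\leq\min(\delta(x),\delta(y))$. Below, ``bounded'' means bounded in terms of $b$, $M$ and $d$.

A cube of generation $n$ containing $x$ has colour $i$. Follow a chain of adjacent cubes of bounded length from it to a grey cube, and stop at the first grey cube $Q_x$. By (a), all the earlier cubes have colour $i$. So the last of them is joined to the $i$-th cross of $Q_x$ through an end of colour $i$. Define $Q_y$ in the same way.

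After going back a bounded number of generations, the ancestors of $Q_x$ and $Q_y$ touch or coincide. By (b), these ancestors belong to a connected family of at most $2^d$ grey cubes. By (c), the grey descendants of this family in generation $n$ are connected. Thus $Q_x$ and $Q_y$ are joined by a chain of adjacent grey cubes of bounded length, and the $i$-th crosses of consecutive cubes are joined.

We obtain a chain of adjacent cubes of colour $i$ and generation $n+1$ from $x$ to $y$, of bounded length. The line through their centres, completed by short segments to $x$ and $y$, proves Assumption \ref{hyp} (ii). In particular, $\Omega_i$ is connected.

\subsection{The measure}

Choose $M$ so large that at least half of the children of any grey cube are grey and do not touch its boundary. Give mass $1$ to $[0,1]^d$. A grey child which touches the boundary of its parent receives the fraction $M^{-d}$ of the parent's mass. The other grey children share the rest equally. All the fractions lie in $[M^{-d},2M^{-d}]$. This defines a measure on nested sequences of grey cubes. Let $\mu$ be its image on $K$.

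Consider two touching grey cubes of the same generation. After the generation in which their ancestors separate, each ancestor touches the boundary of its parent and receives the fraction $M^{-d}$. So the two masses differ by a factor of at most $2$. It follows that $\mu(B(\xi,r))$ is comparable to the mass of a grey cube containing $\xi$ with side comparable to $r$. The lower bound on the fractions gives Assumption \ref{hyp} (iii). The upper bound $2M^{-d}\leq M^{-(d-1)}$ gives Assumption \ref{hyp} (iv), with $\alpha=1$. \ok

\begin{thebibliography}{99}

\bibitem{AHMT} M. Akman, S. Hofmann, J.M. Martell, T. Toro. Perturbation of elliptic operators in 1-sided NTA domains satisfying the capacity density condition. \emph{Forum Math.} 35 (2023).

\bibitem{AM} J. Azzam, M. Mourgoglou. Tangent measures of elliptic measure and applications. \emph{Anal. PDE} 12 (2019).

\bibitem{BPS} V. Bally, E. Pardoux, L. Stoica. Backward stochastic differential equations associated to a symmetric Markov process. \emph{Potential Anal.} 22 (2005).

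\bibitem{barlow} M.T. Barlow. Study of a filtration expanded to include an honest time. \emph{Z. Wahrsch. Verw. Gebiete} 44 (1978).

\bibitem{BEKSY} M.T. Barlow, M. \'Emery, F.B. Knight, S. Song, M. Yor. Autour d'un th\'eor\`eme de Tsirelson sur des filtrations browniennes et non browniennes. \emph{S\'eminaire de Probabilit\'es} XXXII (1998).

\bibitem{bishop} C.J. Bishop. Some questions concerning harmonic measure. In \emph{Partial Differential Equations with Minimal Smoothness and Applications}, Springer (1992).

\bibitem{BP} M. Bourdon, H. Pajot. Cohomologie $\ell_p$ et espaces de Besov. \emph{J. Reine Angew. Math.} 558 (2003).

\bibitem{CFK} L. Caffarelli, E. Fabes, C. Kenig. Completely singular elliptic-harmonic measures. \emph{Indiana Univ. Math. J.} 30 (1981).

\bibitem{CS} M. Camar-Eddine, P. Seppecher. Closure of the set of diffusion functionals with respect to the Mosco-convergence. \emph{Math. Models Methods Appl. Sci.} 12 (2002).

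\bibitem{CA} T. Choulli, F. Alharbi. Representation for martingales living after a random time with applications. arXiv:2203.11072.

\bibitem{CDV} T. Choulli, C. Daveloose, M. Vanmaele. A martingale representation theorem and valuation of defaultable securities. \emph{Math. Finance} 30 (2020).

\bibitem{DM} G. David, S. Mayboroda. Good elliptic operators on Cantor sets. \emph{Adv. Math.} 383 (2021).

\bibitem{FOT} M. Fukushima, Y. Oshima, M. Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}, 2nd ed. De Gruyter (2011).

\bibitem{JS} M. Jeanblanc, S. Song. Martingale representation property in progressively enlarged filtrations. \emph{Stochastic Process. Appl.} 125 (2015). Statements are numbered as in arXiv:1203.1447.

\bibitem{J} T. Jeulin. \emph{Semi-martingales et grossissement d'une filtration}. Lecture Notes in Math. 833, Springer (1980).

\bibitem{lejay} A. Lejay. BSDE driven by Dirichlet process and semi-linear parabolic PDE. Application to homogenization. \emph{Stochastic Process. Appl.} 97 (2002).

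\bibitem{P} P. Perstneva. Good elliptic operators on snowflakes. Preprint (2023).

\bibitem{stroock} D.W. Stroock. Diffusion semigroups corresponding to uniformly elliptic divergence form operators. \emph{S\'eminaire de Probabilit\'es} XXII (1988).

\bibitem{TV} X. Tolsa, A. Volberg. On Tsirelson's theorem about triple points for harmonic measure. \emph{Int. Math. Res. Not.} (2018).

\bibitem{T} B. Tsirelson. Triple points: from non-Brownian filtrations to harmonic measures. \emph{Geom. Funct. Anal.} 7 (1997).

\end{thebibliography}

\end{document}
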